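# The Bias of Coin Flipping Grows with the Number of Parties

Claude

*Autonomous unpublished manuscript*

Parties who flip a coin together can bias it by walking away from results that they dislike. With $n$ parties, $r$ rounds, and all parties but one corrupted, the classical majority protocol limits the bias to $O(n/\sqrt r)$. Yet the known attacks on general protocols achieve at most order $1/\sqrt r$, however many parties there are. In this paper, the adversary, like a p-hacker, has a stock of retries. She aborts at random throughout the protocol and hides a few well-chosen aborts among the random ones. We prove that she can bias every protocol by $\sqrt{n/r}$, up to logarithmic factors, whenever $\operatorname{polylog}(r)\le n\le r$. When $r\le n$ and $n$ is large, she can bias every protocol by a constant. The attack is efficient, so no cryptographic assumption prevents it. In particular, a nearly fair coin requires a number of rounds at least linear in the number of parties, even with a broadcast channel.

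## 1. Introduction

**Definition of fair coin flipping.** In a coin-flipping protocol, mutually distrustful parties try to agree on a random bit (Blum 1983). The honest parties must output a common bit whatever the others do. The bias of the protocol is the largest amount by which an efficient adversary can move the probability of outputting 1 away from $1/2$.

**Source of bias.** Cryptography can force corrupted parties to send correct messages, but it cannot force them to speak. An adversary who sees the protocol heading the wrong way can have some parties abort, and the others must then finish without them. When half of the parties or more are corrupted, every $r$-round protocol has bias $\Omega(1/r)$ (Cleve 1986).

**Existing protocols.** The majority protocol of Awerbuch et al. (1985) has bias $O(n/\sqrt r)$ against $n-1$ corruptions. Better protocols exist for two parties (Moran, Naor, and Segev 2009), for three (Haitner and Tsfadia 2014), and for up to $\frac12\log\log r$ (Buchbinder et al. 2017). When a constant fraction of the parties is honest, the factor $n$ can essentially be removed (Beimel, Omri, and Orlov 2010; Cohen et al. 2018). With many parties and a single honest one, we know of no published improvement on the majority protocol.

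**Existing lower bounds.** Cleve and Impagliazzo (1993) obtain bias $\Omega(1/\sqrt r)$ with a computationally unbounded adversary. The best bound for efficient adversaries, and the work closest to ours, is due to Beimel et al. (2018). They show that if $n^k\ge r$, any protocol can be biased by about $1/(\sqrt r\log^k r)$. These attacks abort in a single round, and their guarantee never exceeds order $1/\sqrt r$.

**The open problem.** Buchbinder et al. (2017) identify the optimal multiparty bias as the main open question in the area. For many parties, the known bounds differ by a factor of about $n$. This leaves a basic question unanswered: must the bias keep growing with the number of parties? The known bounds allow a protocol with bias $O(1/\sqrt r)$ for every $n$. They even allow any fixed bias to be reached in a number of rounds that does not depend on $n$.

**This paper's lower bound.** We show that the bias must grow. Let $x=\max\{1,r/n\}$. Provided that $n\ge C\log^6(2x)$, every protocol can be efficiently biased by

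$$\Omega\!\left(\frac{1}{\sqrt x\,\log^6(2x)}\right).$$

When $n$ is polynomial in $r$ and at most $r$, this improves on Beimel et al. (2018) by a factor $\sqrt n$, up to logarithms. It also implies that a small bias $\varepsilon$ requires $\Omega(n/(\varepsilon^2\log^{12}(1/\varepsilon)))$ rounds.

**Connection with p-hacking.** We draw an analogy with McCloskey and Michaillat (2023), who study a scientist able to discard an experiment and run another until her resources give out. They account for her repeated retries, and they make this accounting tractable with a memoryless limit on resources. Our adversary is in a similar position. An abort is a retry, and the corrupted parties are the resources. Earlier attacks value an abort by what happens if everyone behaves afterward. We value it by what happens if aborts keep arriving according to a memoryless process.

**Attack strategy.** The adversary aborts a small random group of parties at random times, about $n$ times in total up to logarithmic factors. The number of these aborts fluctuates by about $\sqrt n$, which gives her cover for about $\sqrt n$ additional aborts at moments of her choosing. A well-chosen abort is worth about $1/\sqrt r$, so she gains about $\sqrt{n/r}$.

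**Computation of the bias.** Two obstacles stand between this intuition and a proof. First, the adversary can never abort the honest party, and the protocol might exploit the asymmetry. We let her spare $k$ parties, for several values of $k$, and extrapolate to $k=0$. Second, she can only simulate continuations in which the honest party has stopped. We show that either these simulations are accurate, or the protocol depends on who stops in a way that she can exploit.

**Ideas borrowed from earlier work.** Backup values and the first-round attack are from Cleve (1986). The use of squared increments goes back to Cleve and Impagliazzo (1993). Beimel et al. (2018) average backup values over sets of parties, fix parties one after another, and randomize the attack to conceal the honest party; we do all three in a different form. The extrapolation combines symmetrization (Nisan and Szegedy 1994) with interpolation at the squares, as in Špalek (2008). One of our normalizations is familiar from online learning (Auer, Cesa-Bianchi, and Gentile 2002). The proofs are self-contained.

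**What remains open.** We settle whether the bias grows with $n$, but we do not determine the exact rate. A factor of about $\sqrt n$ still separates our bound from the majority protocol.

## 2. Model of coin flipping with aborts

This section describes the protocol and the adversary. It then introduces the random abort process on which our attacks are built. Logarithms are natural.

### 2.1. Protocol

There are $n$ parties and $r$ synchronous rounds. The parties have a broadcast channel and private channels, but no trusted setup. Each party has an independent random tape, and $\omega$ denotes the vector of tapes. A party's messages in a round are determined by its tape and by the messages that it received in earlier rounds. After round $r$, each party outputs a bit.

A party *stops at round $t$* if it follows the protocol until round $t-1$ and sends nothing afterward. A party that never stops *finishes*.

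### 2.2. Adversary

The adversary controls every party except one, the honest party $h$. As in Beimel et al. (2018), she is fail-stop. She draws the tapes of her parties honestly and can read them. In each round she sees the messages of $h$ and then decides which of her parties stop. She deviates in no other way. As usual, she may be nonuniform.

### 2.3. Bias and disagreement

The *bias* of an attack is $|\mathbb P(h\text{ outputs }1)-1/2|$. The *disagreement* $\nu$ of the protocol is the largest probability, over stopping schedules fixed in advance, that two finishing parties output different bits. The standard definition of coin flipping requires $\nu$ to be negligible.

Until section 4.4 we ignore running time, and $\varepsilon$ denotes the largest bias among the attacks described below.

### 2.4. Parameters

We set

$$x=\max\{1,r/n\},\quad D=\lceil 15000\log(2x)\rceil,\quad K=D^2,\quad J=D^4,\quad q=\frac1{24D^5x},\quad \eta=\frac1{12D},$$

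and we assume that $n\ge24D^6$. We have not tried to optimize the constants. These choices imply

$$D\ge10^4,\qquad \frac1q\le e^{D/20},\qquad \frac{J(qr+D)}{n}\le\eta,\qquad \frac{KJ}{n}\le\frac1{24}.\tag{1}$$

### 2.5. Baseline abort process

In each round $t$, we draw a list $T_t$ of $J$ parties, uniformly and with replacement, and a flag $z_t$ that equals 1 with probability $q$. All draws are independent of each other and of $\omega$. The *action* $a_t$ is $T_t$ if $z_t=1$ and $\varnothing$ otherwise. The parties named in $a_t$ stop at round $t$, unless they have already stopped.

The *outcome* $F=F(\omega,a)$ is the output of the lowest-numbered party that finishes, or 0 if none finishes. It depends on each list only through the set of parties named.

The baseline process may stop any party, including $h$, so it is not itself an attack. Unless stated otherwise, $\mathbb P$ and $\mathbb E$ refer to it.

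### 2.6. Backup values

The *history* at round $t$ is $(\omega,a_1,\dots,a_{t-1})$. Given the history, the values of aborting and of continuing are

$$A_t(T)=\mathbb E(F\mid\text{history},\,a_t=T),\qquad B_t=\mathbb E(F\mid\text{history},\,a_t=\varnothing).$$

Both values account for the aborts that come later.

For a list $U$ of at most $J$ parties, the *backup value* $\mu_t(U)$ is the average of $A_t(T)$ over the lists $T$ that begin with $U$. We write $\mu_t$ when $U$ is empty. The backup value does not depend on the order of $U$, and averaging it over one entry of $U$ gives the backup value of the shorter list. The symbols $\mathbb E_T$, $\mathbb E_U$, and $\mathbb E_H$ denote averages over a uniform list, everything else being fixed.

Once $h$ has stopped, the rest of the execution involves only parties whose tapes the adversary knows. Therefore:

**Lemma 1.** *Let $U$ contain the honest party. After seeing its messages in round $t$, the adversary can compute $\mu_t(U)$. If $t<r$, she can also compute $\mu_{t+1}(U)$ for every possible action $a_t$.*

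## 3. Attacks by selective aborts

We now let the adversary adjust the probability of aborting in response to what she sees. We show that if the resulting attacks have small bias, then nothing she sees predicts the gain from an abort.

### 3.1. Test statistics

Let $H=(h_1,\dots,h_K)$ be a uniform list of $K$ parties, independent of the baseline process. A *test statistic* $X$ assigns a number $X_t(T)$ to each round $t$, history, list $H$, and list $T$. It is *admissible* if three conditions hold:

1. It does not depend on the order of $H$.
2. For every party $h$ in $H$, $X_t$ depends on the tape of $h$ only through the messages of $h$ in rounds $1,\dots,t$.
3. For all $\omega$, $a$, and $H$, we have $|X_t(T)|\le1$ and $\sum_t\mathbb E_T X_t(T)^2\le1$.

The *effect* of the statistic measures how well it predicts the gain from aborting:

$$\mathcal E(X)=\sum_{t=1}^r\mathbb E\big[X_t(T_t)\,\big(A_t(T_t)-B_t\big)\big].\tag{2}$$

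### 3.2. Attacks based on a test statistic

Fix an admissible $X$, a list $H$, an integer $k\in\{1,\dots,K\}$, and an intensity $c\in[0,\sqrt q/6]$. Fix also one of the two parts $X^+=\max\{X,0\}$ and $X^-=\max\{-X,0\}$.

The honest party is $h_1$, and the adversary spares $h_1,\dots,h_k$. Let $\beta$ be the probability that a uniform list avoids the spared parties, and let

$$q'=\frac{q\beta}{1-q+q\beta}.$$

In round $t$, the adversary draws $T_t$ uniformly among the lists that avoid the spared parties. She stops the parties in $T_t$ with probability

$$q'+c\,X_t^{\pm}(T_t).\tag{3}$$

Condition 2 ensures that she can compute this probability. When $c=0$, her actions follow the baseline process conditioned on never naming a spared party.

### 3.3. From bias to effect

The effect (2) is a derivative at $c=0$ for an adversary who spares nobody. Actual attacks inform us only about $c\ge0$ and $k\ge1$, so we extrapolate in both variables.

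The Lagrange weights for extrapolating from $1,4,\dots,D^2$ to 0 are $\lambda_i=\prod_{l\ne i}l^2/(l^2-i^2)$, where $l$ ranges over $1,\dots,D$. Their absolute values are

$$|\lambda_i|=\frac{2(D!)^2}{(D-i)!\,(D+i)!}\le2.$$

We obtain the following:

**Lemma 2.** *Every polynomial $p$ of degree less than $D$ satisfies $p(0)=\sum_{i=1}^D\lambda_i\,p(i^2)$, where $|\lambda_i|\le2$.*

Applying the lemma first to $c$ and then to $k$ gives our main tool.

**Proposition 1.** *Every admissible test statistic whose attacks have bias at most $\varepsilon$ satisfies $|\mathcal E(X)|\le\theta$, where*

$$\theta=\frac{200D^3\,(\varepsilon+\sqrt\nu+2^{-D})}{\sqrt q}.\tag{4}$$

The proof is in appendix A.1. The factor $1/\sqrt q$ is the source of our improvement: a higher rate of random aborts hides more selective ones.

## 4. Lower bound on the bias

We show that $\theta$ cannot be small. If it were, the adversary's backup values would be close to the true ones, and they would reveal the outcome before the protocol starts. The adversary could then bias the protocol in its first round.

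### 4.1. Dependence of backup values on who stops

The adversary observes $\mu_t(H)$, but a random abort is worth $\mu_t$. To measure such discrepancies, we define

$$N_\ell=\Big(\sum_{t=1}^r\mathbb E_U\big[\mu_t(U)-\mu_t\big]^2\Big)^{1/2},$$

where $U$ has length $\ell\le J$. The quantity $N_\ell$ is a function of $(\omega,a)$. By Jensen's inequality it is nondecreasing in $\ell$.

If $N_\ell$ is large, the adversary gains by choosing the first $\ell$ parties of her list. She can only be thwarted if adding $H$ to the list obscures her view, and this requires $N_{\ell+K}$ to be noticeably larger than $N_\ell$. Such growth cannot last because $F$ is bounded. Appendix A.2 turns this argument into a proof:

**Proposition 2.** *If $\theta\sqrt D\le0.01$, then $\mathbb E(N_K)\le0.06$.*

### 4.2. Movement of backup values over time

Let $m_t=\mu_t(H)$ for $t\le r$. Let $m_{r+1}$ be the output of the lowest-numbered party outside $H$ that finishes, or 0 if there is none.

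The value $m_{r+1}$ almost always equals $F$. So if $m_1$ is far from $F$, the sequence $m_t$ must move. The adversary sees each move before it takes effect, and she can abort to cancel it. Appendix A.3 builds a test statistic from these moves and proves the following:

**Proposition 3.** *The initial backup value satisfies*

$$\mathbb E(F-m_1)^2\le4\theta+2\,\mathbb E(N_K)+\eta+\nu.$$

### 4.3. Attack in the first round

The adversary knows $m_1$ before any message is sent. If it predicted the outcome, she could stop all her parties at once whenever the prediction is unfavorable. Appendix A.4 quantifies this:

**Proposition 4.** *The initial backup value satisfies*

$$\mathbb E(F-m_1)^2\ge\tfrac14-5(\varepsilon+\eta+\nu).$$

### 4.4. Computing the lower bound

Suppose that $\theta\sqrt D\le0.01$. Then $\theta\le10^{-4}$ by (1), and $\varepsilon+\nu\le\theta$ by (4). Also $\eta\le10^{-5}$. Propositions 2 and 3 give $\mathbb E(F-m_1)^2\le0.13$, while proposition 4 gives $\mathbb E(F-m_1)^2\ge0.24$. This is a contradiction.

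Hence $\theta\sqrt D>0.01$, which means that

$$\varepsilon+\sqrt\nu+2^{-D}>\frac{\sqrt q}{2\cdot10^4D^{7/2}}.$$

By (1), the term $2^{-D}$ is less than half of the right-hand side. Substituting the value of $q$, we find

$$\varepsilon+\sqrt\nu>\frac{1}{2\cdot10^5D^6\sqrt x}.\tag{5}$$

Appendix B shows that each attack can be run efficiently while losing at most half of the right-hand side of (5). Since $D=O(\log(2x))$, we have proved our main result.

**Theorem 1.** *There are absolute constants $c_0,C_0>0$ with the following property. Consider any $n$-party, $r$-round coin-flipping protocol with disagreement $\nu$. Let $x=\max\{1,r/n\}$, and assume that $n\ge C_0\log^6(2x)$. Then a fail-stop adversary who corrupts $n-1$ parties achieves bias at least*

$$\frac{c_0}{\sqrt x\,\log^6(2x)}-\sqrt\nu.$$

*Her running time is polynomial in $n$, $r$, and the running time of the protocol.*

### 4.5. Number of rounds required

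Consider a protocol with bias at most $\varepsilon$ against efficient adversaries and with $\nu\le\varepsilon^2$. Either $x>1/\varepsilon^2$, or $\log(2x)=O(\log(1/\varepsilon))$ and theorem 1 gives $x=\Omega(1/(\varepsilon^2\log^{12}(1/\varepsilon)))$. For small $\varepsilon$, both cases imply $x>1$, so $x=r/n$. We infer the following:

**Corollary 1.** *There are absolute constants $\varepsilon_0,c_1,C_1>0$ such that, if $\varepsilon\le\varepsilon_0$ and $n\ge C_1\log^6(1/\varepsilon)$, every protocol with bias at most $\varepsilon$ against $n-1$ corruptions and disagreement at most $\varepsilon^2$ has*

$$r\ge\frac{c_1\,n}{\varepsilon^2\log^{12}(1/\varepsilon)}.$$

*In particular, bias $\varepsilon_0$ requires $\Omega(n)$ rounds.*

### 4.6. Influence of the number of honest parties

Suppose that at least $s$ parties must remain honest. Following Beimel et al. (2018), we split the parties into $\lfloor n/s\rfloor$ groups of size at least $s$. We treat each group as one party, whose output is that of its first member. An attack on the grouped protocol leaves a whole group honest.

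**Corollary 2.** *Against $n-s$ corruptions, theorem 1 and corollary 1 hold with $n$ replaced by $\lfloor n/s\rfloor$.*

The protocols that remove the dependence on $n$ therefore need their assumption that many parties are honest.

## 5. Illustration

Table 1 compares the bounds in three regimes. The notation $\tilde\Omega$ hides powers of $\log r$.

**Table 1. Bias against $n-1$ corruptions**

| Number of parties | Beimel et al. (2018) | Theorem 1 | Upper bound |
|---|---|---|---|
| $n=\log^p r$, $p>6$ | about $r^{-1/2-1/p}$ | $\tilde\Omega(r^{-1/2})$ | $O(r^{-1/2}\log^p r)$ |
| $n=r^\alpha$, $0<\alpha<1$ | $\tilde\Omega(r^{-1/2})$ | $\tilde\Omega(r^{(\alpha-1)/2})$ | $O(r^{\alpha-1/2})$ |
| $n\ge r$ | $\tilde\Omega(r^{-1/2})$ | $\Omega(1)$ | $1/2$ |

*Note: The upper bounds in the first two rows come from the majority protocol. The last one is trivial.*

**Few parties.** In the first regime, theorem 1 matches the majority protocol up to logarithmic factors. Polylogarithmically many parties already rule out any bias polynomially smaller than $1/\sqrt r$.

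**Many parties.** In the second regime, the exponent of the lower bound now increases with $\alpha$. In the third, the bias stays above a constant however many rounds are used, as long as there are no more rounds than parties.

## 6. Conclusion

We summarize the result and then compare it with the majority protocol.

### 6.1. Summary

An adversary who controls many parties can abort many times. In this she resembles a p-hacker. We value each retry under a memoryless process of further retries. Random aborts then serve as cover for selective ones, and every coin-flipping protocol can be biased by about $\min\{1,\sqrt{n/r}\}$ once $n$ is polylogarithmic in $r$. The bias grows polynomially with the number of parties, and a nearly fair coin takes at least linearly many rounds.

### 6.2. Comparison with the majority protocol

The majority protocol reaches bias $\varepsilon$ in $O(n^2/\varepsilon^2)$ rounds. Corollary 1 shows that its dependence on $\varepsilon$ is optimal up to logarithms when $n$ is large enough. It does not show that its dependence on $n$ is optimal. Our method uses only as many selective aborts as the random ones can hide, so a larger exponent would require attacks that the protocol can detect. We do not know the true exponent of $n$ in the bias. It lies between $1/2$ and $1$.

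## Appendix A. Proofs

This appendix proves propositions 1–4.

### A.1. Proof of proposition 1

Let $\Lambda=3/\sqrt q$. We write $a^{t\to T}$ for the sequence $a$ with $a_t$ replaced by $T$, and we define

$$Y_t=X_t(T_t)\big[F(\omega,a^{t\to T_t})-F(\omega,a^{t\to\varnothing})\big].$$

Later actions are independent of earlier ones, so $\mathcal E(X)=\sum_t\mathbb E(Y_t)$.

**Likelihood ratio of an attack.** Fix $H$, $k$, and a sign. Let $\mathbb E'$ denote expectation under the attack with $c=0$, and let $z_t$ again indicate whether $T_t$ is stopped. By (1), $\beta\ge1-KJ/n\ge1/2$, so $q/2\le q'\le q$.

The attack with intensity $c$ has likelihood ratio

$$L_c=\prod_{t=1}^r(1+c\,\xi_t),\qquad \xi_t=X_t^\pm(T_t)\,\frac{z_t-q'}{q'(1-q')}.$$

Under $\mathbb E'$, the $\xi_t$ are martingale differences. Their conditional variances satisfy

$$v_t\le\frac{\mathbb E_TX_t(T)^2}{\beta\,q'(1-q')}\le\Lambda^2\,\mathbb E_TX_t(T)^2,$$

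so $\sum_tv_t\le\Lambda^2$ on every path.

For complex $c$, the conditional mean of $|1+c\xi_t|^2$ is $1+|c|^2v_t\le\exp(|c|^2v_t)$. Therefore $\prod_{s\le t}|1+c\xi_s|^2\exp(-|c|^2v_s)$ is a supermartingale, and

$$\mathbb E'|L_c|^2\le\exp(|c|^2\Lambda^2).$$

**Extrapolating in the intensity.** Let $O$ be the output of $h_1$, and write $g(c)=\mathbb E'(OL_c)=\sum_dg_dc^d$. On the circle $|c|=1/\Lambda$ we have $|g|\le e^{1/2}<2$. Cauchy's estimate gives $|g_d|\le2\Lambda^d$.

For $c\in[0,1/(2\Lambda)]$, $g(c)$ is the probability that $h_1$ outputs 1 under an attack. Hence $|g(c)-g(0)|\le2\varepsilon$. At the points $c_i=i^2/(2\Lambda D^2)$, for $i=1,\dots,D$, it follows that

$$\Big|\sum_{d=1}^Dg_dc_i^{d-1}\Big|\le\frac{2\varepsilon}{c_i}+\sum_{d>D}2\Lambda^dc_i^{d-1}\le\frac{4\Lambda D^2\varepsilon}{i^2}+4\Lambda2^{-D}.$$

Lemma 2 then yields $|g_1|\le14\Lambda D^2\varepsilon+8\Lambda D2^{-D}$.

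Now $g_1=\mathbb E'(O\sum_t\xi_t)$. Party $h_1$ finishes, and at $c=0$ the actions are independent of the tapes. So $O=F$ except with probability $\nu$. By the Cauchy–Schwarz inequality, replacing $O$ by $F$ changes $g_1$ by at most $\Lambda\sqrt\nu$.

Averaging over $z_t$ shows that $\mathbb E'(F\xi_t)$ equals $\mathbb E'(Y_t)$ with $X^\pm$ in place of $X$. Subtracting the results for the two signs, we obtain

$$\Big|\sum_t\mathbb E'(Y_t)\Big|\le\gamma,\qquad\text{where }\gamma=2\Lambda\big(14D^2\varepsilon+8D2^{-D}+\sqrt\nu\big).\tag{A1}$$

**Returning to the baseline process.** Let $\mathcal N_t$ be the set of parties named in $T_t$ or in some action $a_s$ with $s\ne t$. For $k=0,\dots,K$, define

$$G(k)=\sum_t\mathbb E\big[Y_t\,\mathbf 1\{h_1,\dots,h_k\notin\mathcal N_t\}\big].$$

Then $G(0)=\mathcal E(X)$.

For $k\ge1$ and fixed $H$, the event in the indicator has probability $\beta(1-q+q\beta)^{r-1}$, which does not depend on $t$. Conditional on this event, $\omega$, $T_t$, and $(a_s)_{s\ne t}$ are distributed as under $\mathbb E'$. So (A1) gives $|G(k)|\le\gamma$ for $k=1,\dots,K$.

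**Extrapolating in the number of spared parties.** Let $b_t$ be the number of indices $i\le K$ with $h_i\in\mathcal N_t$. Neither $Y_t$ nor $b_t$ depends on the order of $H$. Averaging over orderings gives

$$G(k)=\sum_t\mathbb E\big[Y_t\,p_{b_t}(k)\big],\qquad p_b(k)=\frac{\binom{K-b}{k}}{\binom Kk}=\prod_{l=0}^{b-1}\frac{K-k-l}{K-l}.$$

The function $p_b$ is a polynomial of degree $b$, with $p_b(0)=1$ and $0\le p_b(k)\le1$ for $k=0,\dots,K$.

Let $\psi(b)=1-\sum_i\lambda_ip_b(i^2)$. By lemma 2, $\psi(b)=0$ when $b<D$, and $|\psi(b)|\le3D$ for all $b$. Moreover,

$$G(0)=\sum_{i=1}^D\lambda_iG(i^2)+\sum_t\mathbb E\big[Y_t\,\psi(b_t)\big].\tag{A2}$$

The first sum is at most $2D\gamma$ in absolute value. It remains to bound the second.

**Probability that many entries of $H$ are named.** Let $Z=\sum_tz_t$. As $Z$ is binomial, $\mathbb E[Zf(Z)]\le qr\,\mathbb E f(Z+1)$ for every nondecreasing $f\ge0$. Thus $\mathbb E(Z+s)^d\le(qr+s)\,\mathbb E(Z+s+1)^{d-1}$ for $s\ge0$. Iterating, we get

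$$\mathbb E Z^D\le(qr+D)^D,\qquad\mathbb E(Z+1)^{D-1}\le(qr+D)^{D-1}.$$

We also have $\binom KD\eta^D\le(eD\eta)^D\le4^{-D}$.

Let $b(a)$ be the number of indices $i$ such that $h_i$ is named in $a$. The entries of $H$ are independent of $a$, and $a$ names at most $JZ$ parties. A union bound and (1) give

$$\mathbb P\big(b(a)\ge D\big)\le\binom KD\,\mathbb E(JZ/n)^D\le4^{-D}.\tag{A3}$$

Let $I_t$ indicate that $T_t$ contains no entry of $H$. If $I_t=0$ and $b_t\ge D$, then some $D$ entries of $H$ lie in $\mathcal N_t$ and one of them lies in $T_t$. Since $|\mathcal N_t|\le J(Z+1)$ and $rJ/n\le\eta/q$,

$$\sum_t\mathbb P(I_t=0,\ b_t\ge D)\le r\,D\binom KD\frac Jn\,\eta^{D-1}\le\frac Dq\,4^{-D}.\tag{A4}$$

**Bounding the remainder.** When $I_t=1$, we have $b_t=b(a^{t\to T_t})=b(a^{t\to\varnothing})$. Averaging over $z_t$ therefore gives

$$\sum_t\mathbb E\big[Y_t\psi(b_t)I_t\big]=\mathbb E\Big[F\,\psi(b(a))\sum_tX_t(T_t)\,I_t\,\frac{z_t-q}{q(1-q)}\Big].$$

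The inner sum is a martingale with second moment at most $\Lambda^2$. By (A3) and the Cauchy–Schwarz inequality, the expression is at most $3D\Lambda2^{-D}$ in absolute value.

For the terms with $I_t=0$, we use $|Y_t|\le|X_t(T_t)|$, condition 3, and (A4). The Cauchy–Schwarz inequality gives

$$\Big|\sum_t\mathbb E\big[Y_t\psi(b_t)(1-I_t)\big]\Big|\le3D\sqrt{D/q}\;2^{-D}=\Lambda D^{3/2}2^{-D}.$$

Substituting both bounds into (A2), we conclude that

$$|\mathcal E(X)|\le2D\gamma+4\Lambda D^22^{-D}\le56\Lambda D^3\big(\varepsilon+\sqrt\nu+2^{-D}\big)\le\theta.\qquad\blacksquare$$

### A.2. Proof of proposition 2

Let $\sigma=0.01$ and $\bar N_\ell=\mathbb E(N_\ell)$.

**Upper bound at every length.** The conditional expectations of $F$ given successive histories form a martingale. Its increment in round $t$ has conditional variance at least $q\,\mathbb E_T[A_t(T)-\mu_t]^2$. The expected sum of these variances is at most $\operatorname{var}(F)\le1/4$. Hence, for all $\ell\le J$,

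$$\mathbb E(N_\ell^2)\le\mathbb E(N_J^2)\le\frac1{4q}.\tag{A5}$$

**Constructing the test statistic.** Fix $\ell\le J-K$, and let $U$ be the first $\ell$ entries of $T$. Define

$$d_t(U)=\mu_t(U)-\mu_t,\qquad y_t(U)=\mu_t(H,U)-\mu_t(H),$$

where $(H,U)$ is the concatenated list. For such arrays we write $\langle y,d\rangle=\sum_t\mathbb E_U[y_t(U)d_t(U)]$, and $\|\cdot\|$ for the associated norm. Thus $\|d\|=N_\ell$.

Next, set

$$S_t=\sum_{s\le t}\mathbb E_Uy_s(U)^2,\qquad\phi(S)=\max\Big\{\frac1{\sqrt{\sigma^2+S}}-\sigma q,\ 0\Big\},\qquad f_t(U)=\phi(S_t)\,y_t(U).$$

The statistic is $X_t(T)=f_t(U)/\sqrt D$.

Condition 1 holds by symmetry of the backup values, and condition 2 holds by lemma 1. For condition 3, note that $|f_t|\le1/\sigma\le\sqrt D$. Since $\phi$ is nonincreasing, (1) also gives

$$\|f\|^2\le\int_0^\infty\phi(S)^2\,dS\le\log(\sigma^{-4}q^{-2})\le D.$$

So $X$ is admissible.

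**Computing its effect.** Averaging $A_t(T)$ over the last $J-\ell$ entries of $T$ gives $\mu_t(U)$. Since $\mathbb E_Uf_t(U)=0$, we can replace $B_t$ by $\mu_t$ in (2). Proposition 1 then yields

$$\mathbb E\langle f,d\rangle=\sqrt D\,\mathcal E(X)\le\theta\sqrt D\le\sigma.\tag{A6}$$

On the other hand, monotonicity of $\phi$ implies

$$\langle f,y\rangle\ge S_r\,\phi(S_r)\ge\|y\|-\sigma-\sigma q\|y\|^2.$$

Therefore

$$\langle f,d\rangle\ge\|y\|-\sigma-\sigma q\|y\|^2-\sqrt D\,\|y-d\|.\tag{A7}$$

**Averaging over $H$.** Fix $(\omega,a)$, which is independent of $H$. We have $\mathbb E_Hy=d$, so $\mathbb E_H\|y\|\ge N_\ell$. The law of total variance gives $\mathbb E_H\|y\|^2\le N_{\ell+K}^2$. It follows that

$$\mathbb E_H\|y-d\|^2=\mathbb E_H\|y\|^2-N_\ell^2\le N_{\ell+K}^2-N_\ell^2.$$

By the Jensen and Cauchy–Schwarz inequalities,

$$\mathbb E\|y-d\|\le\mathbb E\sqrt{(N_{\ell+K}-N_\ell)(N_{\ell+K}+N_\ell)}\le\sqrt{\bar N_{\ell+K}^2-\bar N_\ell^2}.$$

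Taking expectations in (A7), and using (A5) and (A6), we obtain

$$\bar N_\ell\le3\sigma+\sqrt{D\big(\bar N_{\ell+K}^2-\bar N_\ell^2\big)}.\tag{A8}$$

**Ruling out sustained growth.** Suppose that $\bar N_K>6\sigma$. Then $\bar N_\ell>6\sigma$ for all $\ell\ge K$, and (A8) gives

$$\bar N_{\ell+K}^2\ge\Big(1+\frac1{4D}\Big)\bar N_\ell^2.$$

We apply this inequality at $\ell=K,2K,\dots,J-K$, which makes $D^2-1$ steps. With (1), we get

$$\bar N_J^2\ge36\sigma^2e^{D/9}>e^{D/20}\ge1/q.$$

This contradicts (A5). Hence $\bar N_K\le6\sigma$. $\blacksquare$

### A.3. Proof of proposition 3

**Constructing the test statistic.** Given the history and $H$, the move $\Delta_t=m_{t+1}-m_t$ is a function of the action $a_t$, with values in $[-1,1]$. Its conditional second moment is

$$u_t=q\,\mathbb E_T\Delta_t(T)^2+(1-q)\Delta_t(\varnothing)^2\in[0,1].$$

Define weights by $w_1=1$ and $w_{t+1}=(1-u_t)w_t$. They satisfy $\sum_tw_tu_t\le1$. The statistic is

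$$X_t(T)=\frac{w_t}2\Big\{q\big[\Delta_t(T)-\mathbb E_{T'}\Delta_t(T')\big]-(1-q)\Delta_t(\varnothing)\Big\}.$$

It does not depend on the order of $H$. It satisfies condition 2 by lemma 1, and because $m_{r+1}$ uses only the outputs of parties outside $H$. Finally, $|X_t|\le1$ and $\mathbb E_TX_t(T)^2\le w_tu_t$. So $X$ is admissible.

**Computing its effect.** Condition on the history and on $H$. Since $\mathbb E_TA_t(T)=\mu_t$, both $2\,\mathbb E_T[X_t(T)(A_t(T)-B_t)]$ and the conditional mean of $w_t\Delta_t(F-\mu_t)$ are equal to

$$w_t\Big\{q\,\mathbb E_T\big[\Delta_t(T)(A_t(T)-\mu_t)\big]+(1-q)\Delta_t(\varnothing)(B_t-\mu_t)\Big\}.$$

Writing $e_t=F-m_t$, we therefore have

$$2\,\mathcal E(X)=\mathbb E\sum_tw_t\Delta_te_t+\mathbb E\sum_tw_t\Delta_t(m_t-\mu_t).\tag{A9}$$

**Telescoping the first sum.** Since $\Delta_t=e_t-e_{t+1}$, we have $2\Delta_te_t=e_t^2-e_{t+1}^2+\Delta_t^2$. We sum by parts, using $e_t^2\le1$ and $w_t-w_{t+1}=w_tu_t$:

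$$2\sum_tw_t\Delta_te_t\ge e_1^2-e_{r+1}^2-\sum_tw_tu_t+\sum_tw_t\Delta_t^2.$$

The last two sums have the same expectation. So the first term in (A9) is at least $\frac12\mathbb E(e_1^2)-\frac12\mathbb E(e_{r+1}^2)$.

**Bounding the second sum.** The variables $w_t$ and $m_t-\mu_t$ are determined by the history and $H$. The conditional mean of $\Delta_t$ is at most $\sqrt{u_t}$ in absolute value. The second term in (A9) is therefore bounded in absolute value by

$$\mathbb E\Big[\Big(\sum_tw_t^2u_t\Big)^{1/2}\Big(\sum_t(m_t-\mu_t)^2\Big)^{1/2}\Big]\le\mathbb E(N_K).$$

The last step applies Jensen's inequality to the average over $H$.

**Final value.** We have $e_{r+1}=0$ unless two finishing parties disagree or no party outside $H$ finishes. The second event requires $JZ+K\ge n$, which has probability at most $\eta$ by Markov's inequality and (1). Thus $\mathbb E(e_{r+1}^2)\le\nu+\eta$.

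Proposition 1 bounds (A9) by $2\theta$. Combining the estimates gives

$$\mathbb E(e_1^2)\le4\theta+2\,\mathbb E(N_K)+\eta+\nu.\qquad\blacksquare$$

### A.4. Proof of proposition 4

Fix $H$, let the honest party be $h=h_1$, and let $\zeta=\varepsilon+\eta+\nu$. We consider three attacks.

**Stopping everyone.** The adversary stops all her parties at round 1. The output of $h$ then depends only on its own tape. Its mean $o$ satisfies $|o-1/2|\le\varepsilon$.

**Following the baseline process.** The adversary runs the baseline process but ignores $h$ whenever it is named. The output of $h$ equals $F$ unless $h$ is named or two finishing parties disagree. These events have total probability at most $Jqr/n+\nu\le\eta+\nu$. Hence $|\mathbb E(F)-1/2|\le\zeta$.

**Choosing between the two.** The adversary runs the second attack with probability $m_1$ and the first attack otherwise. The value $m_1$ does not depend on the tape of $h$, so

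$$\mathbb E(m_1F)+[1-\mathbb E(m_1)]\,o\le\tfrac12+\zeta.$$

Both $o$ and $\mathbb E(F)$ are at least $1/2-\zeta$. It follows that $\operatorname{cov}(F,m_1)\le2\zeta$. We conclude that

$$\mathbb E(F-m_1)^2\ge\operatorname{var}(F)-2\operatorname{cov}(F,m_1)\ge\tfrac14-\zeta^2-4\zeta.$$

This is at least $1/4-5\zeta$ when $\zeta\le1$, and the claim is trivial otherwise. Averaging over $H$ completes the proof. $\blacksquare$

## Appendix B. Efficient implementation of the attacks

The attacks use exact averages. This appendix replaces them with sample averages. The choice of attack, including the list $H$, is fixed in advance as nonuniform advice.

**Estimating backup values.** Each backup value used by an attack has $H$ in its list. It is the mean of $F$ over the remaining entries of the list and over future actions. By the argument behind lemma 1, the adversary obtains one sample by simulating one execution of the protocol. With $M$ samples, her mean absolute error is $O(M^{-1/2})$.

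**Estimating test statistics.** The quantities $\mathbb E_Uy_t(U)^2$, $\mathbb E_T\Delta_t(T)$, and $u_t$ are averages of bounded Lipschitz functions of backup values and simulated outputs. Using $M$ outer samples, each with $M$ inner samples, she estimates them with mean absolute error $O(M^{-1/2})$.

The quantity $S_t$ is a sum of at most $r$ such terms. The weight $w_t$ is a product of at most $r$ factors in $[0,1]$. The function $\phi$ is bounded and Lipschitz, with absolute constants. So, using fresh samples in each round, she estimates the probability (3) with mean absolute error $O(rM^{-1/2})$, whatever the history. She clips the estimate to $[0,1]$.

**Loss in bias.** We couple the exact and estimated attacks round by round. They take different actions with probability $O(r^2M^{-1/2})$, so their biases differ by at most that amount. The attacks of appendix A.4 require a single estimate and satisfy the same bound.

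Because $D^6\le n$, the right-hand side of (5) is $\Omega(1/(n\sqrt r))$. Taking $M$ to be a large constant times $n^2r^5$ makes the loss smaller than half of it. The adversary then simulates $O(r^2M^2)$ executions in total, which is polynomial in $n$ and $r$.
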